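\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setup}[thm]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Algebraic hyperbolicity of neighbourhoods]
{Algebraic hyperbolicity of neighbourhoods of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subseteq\PP^N$ be a projective variety of any dimension and with any singularities. We prove a neighbourhood form of Demailly's conjecture: $X$ is Kobayashi hyperbolic if and only if some Euclidean neighbourhood of $X$ is algebraically hyperbolic. More precisely, if $X$ contains an entire curve, then every neighbourhood of $X$ contains compact curves of arbitrarily large degree $d$ and genus at most $d^{1/2+o(1)}$. Hence a subquadratic bound for the degree in terms of the genus near $X$ already forces $X$ to be hyperbolic.
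\end{abstract}

\subjclass[2020]{32Q45, 32H30, 14E30}
\keywords{algebraic hyperbolicity, entire curve, Demailly's conjecture, ample canonical divisor}

\maketitle

\section{Introduction}

All varieties are complex and irreducible, and neighbourhoods are taken in the Euclidean topology. A \emph{curve} in a subset $U\subseteq\PP^N$ is a non-constant holomorphic map $\gamma:S\to\PP^N$ from a compact connected Riemann surface, with image in $U$. Its \emph{genus} is $g(S)$ and its \emph{degree} is $\deg\gamma^*\OO(1)$. We call $U$ \emph{algebraically hyperbolic} if there is a $c>0$ such that
$$2g(S)-2\ \ge\ c\deg\gamma$$
for every curve in $U$. For a projective variety this is the definition of Demailly \cite{De}. A projective variety $X$ is \emph{Brody hyperbolic} if it contains no entire curve, i.e., no non-constant holomorphic image of $\C$. By \cite{Br}, this is the same as Kobayashi hyperbolicity.

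Brody hyperbolicity implies algebraic hyperbolicity. The latter implies that $X$ is \emph{algebraic Lang hyperbolic}: every morphism from an abelian variety to $X$ is constant (cf.~\cite{De}, \cite{JK}). Lang \cite{La} expected that hyperbolicity can be recognized from such algebraic data alone. The weakest standard form of this expectation is due to Demailly.

\begin{conjecture}\label{Dem}
An algebraically hyperbolic projective variety is Brody hyperbolic.
\end{conjecture}

We recall some related work. Hu, Meng and Zhang \cite{HMZ} showed that all subvarieties of an algebraic Lang hyperbolic variety are of general type, assuming a weak form of abundance and that no Calabi--Yau variety is algebraic Lang hyperbolic. Under the analytic hypothesis of Brody hyperbolicity, this conclusion has recently been obtained without conjectures: see \cite{OA} for the ampleness of $K_X$ in the smooth K\"ahler case and \cite{QT1} for singular spaces. These results produce entire curves, not compact ones. Conjecture \ref{Dem} for smooth surfaces of general type follows from the preprint \cite{GHX}. The authors of \cite{QT2} obtain it in higher dimensions under a curvature condition and a hypothesis on the resolution of foliations.

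Two earlier results hold in all dimensions. Duval \cite{Du} characterized hyperbolicity by a linear isoperimetric inequality for holomorphic \emph{discs}. Demailly, Lempert and Shiffman \cite{DLS} approximated discs by pieces of algebraic curves, without control of the genus in terms of the degree.

Theorems \ref{ThA} and \ref{ThB} are the main results of this paper. They show that Conjecture \ref{Dem} holds for every $X$, and in every embedding, once the test curves are allowed to lie arbitrarily close to $X$.

\begin{theorem}\label{ThA}
Let $X\subseteq\PP^N$ be a projective variety. The following are equivalent.
\begin{itemize}
\item[(1)] $X$ is Brody hyperbolic.
\item[(2)] Some neighbourhood of $X$ in $\PP^N$ is algebraically hyperbolic.
\item[(3)] There are a neighbourhood $U$ of $X$ in $\PP^N$ and constants $C,\eta>0$ such that $\deg\gamma\le C(1+g(S))^{2-\eta}$ for every curve $\gamma:S\to U$.
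\end{itemize}
\end{theorem}

The substance lies in the following closing theorem for entire curves.

\begin{theorem}\label{ThB}
Let $X\subseteq\PP^N$ be a projective variety containing an entire curve. Then for every neighbourhood $U$ of $X$ and every $\eta>0$, there are curves $\gamma:S\to U$ of arbitrarily large degree with
$$g(S)\le(\deg\gamma)^{1/2+\eta}.$$
\end{theorem}

Together with \cite{QT1}, this gives the conclusions of \cite{HMZ} below from a hypothesis on compact curves only. No conjecture on Calabi--Yau varieties is needed.

\begin{corollary}\label{CorA}
Let $X\subseteq\PP^N$ be a projective variety satisfying Theorem $\ref{ThA}\,(3)$. Then every subvariety of $X$, including $X$ itself, is of general type. If $X$ has at worst Kawamata log terminal $($klt$)$ singularities, then $K_X$ is ample.
\end{corollary}

\begin{remark}
(1) We do not prove Conjecture \ref{Dem} itself, nor the conjecture on Calabi--Yau varieties used in \cite{HMZ}, because our curves need not lie on $X$. Theorem \ref{ThA} shows that Conjecture \ref{Dem} is equivalent to a statement about compact curves: algebraic hyperbolicity spreads from a variety to some neighbourhood of it.

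(2) The implication $(3)\Rightarrow(2)$ is a gap theorem. Near a projective variety, the degree either is bounded linearly by the genus or grows at least almost quadratically. This resembles Gromov's gap for isoperimetric functions of groups. We do not claim that the exponent $2$ is optimal.

(3) Theorems \ref{ThA} and \ref{ThB} use only classical results. The preprint \cite{QT1} enters only in Corollary \ref{CorA}.
\end{remark}

\begin{setup}
{\bf Comments about the proofs.}
An entire curve contains discs of area about $A$ whose boundary has complexity about $\sqrt A$. We close such a disc by a smooth, non-holomorphic cap of size $\sqrt A$. The $\db$-error on the cap is cancelled by many simple poles with tiny residues, as in the approximation schemes of Mergelyan and Vitushkin. Each pole would create a line leaving $U$, so we graft a compact curve of $X$ in its place. Grafting to cancel a $\db$-error goes back to Donaldson \cite{Do} and Gournay \cite{Go}, who use rational curves.

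Our $X$ may have no rational curves, and $\OO(1)$ is in general special on the curves we graft. So the gluing is obstructed. \emph{The key point is that the entire curve can remove these obstructions itself.} The disc contains many almost independent places where it can be perturbed freely. We call them anchors, and find them by Ahlfors' theory of covering surfaces. Each graft is joined to boundedly many anchors by handles, which does not change the order of magnitude of the genus.
\end{setup}

\section{Preliminary results}

\begin{setup}\label{conv}
{\bf Convention, notation and terminology.}
We give $\PP^N$ the Fubini--Study form $\omega$, with lines of area one. The norm on $\OO(1)$ is such that the coordinates satisfy $\sum|Z_i|^2=1$. We write $D(z,r)$ for a disc in $\C$. The letters $c,C$ denote positive constants independent of the large parameter $A$, and $o(1)$ refers to $A\to\infty$. We use three classical facts.
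\begin{itemize}
\item[(i)] There is an $\eps_0>0$ such that holomorphic maps $D(0,1)\to\PP^N$ of area $\le\eps_0$ have uniformly bounded derivatives of each order on $D(0,\frac12)$. An entire curve of finite area extends to $\PP^1$ (cf.~\cite[Ch.~4]{MS}).
\item[(ii)] A sequence of holomorphic discs in $\PP^N$ whose derivatives are unbounded on a compact set has a reparametrized subsequence converging to an entire curve with bounded derivative (cf.~\cite{Br}). By (i), discs of bounded area in a projective variety without rational curves therefore form a normal family.
\item[(iii)] Fix five discs in $\PP^1$ with disjoint closures. Let $q$ be a meromorphic function on a closed disc, with mean sheet number $S_q$ and spherical boundary length $L_q$. A \emph{simple island} is a relatively compact domain mapped conformally by $q$ onto one of the five discs. There are at least $S_q-CL_q$ simple islands (Ahlfors; cf.~\cite[Ch.~5]{Ha}).
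\end{itemize}
\end{setup}

Let $F:\C\to\PP^N$ be holomorphic. A \emph{collar of size $A$} for $F$ is a smooth function $\rho:\R/2\pi\Z\to(0,\frac1{40}]$ such that $F$ has area $\le\eps_0$ on each $D(e^{i\theta},20\rho(\theta))$, and
$$\rho\ge c/A,\qquad |\rho^{(k)}|\le C_k\rho^{1-k},\qquad \ell:=\int\frac{d\theta}{\rho}\le C\sqrt A,\qquad \ell\in\Z .$$

\begin{lemma}\label{collar}
Suppose that $F:\C\to\PP^N$ is holomorphic and has area $\le A$ on $\{1\le|z|\le2\}$, with $A$ large. Then $F(rz)$ has a collar of size $A$ for some $r\in[1,2]$.
\end{lemma}

\begin{proof}
Cut the annulus into concentric annuli of width $w=1/\lceil\sqrt A\rceil$. One of them has area $\le\sqrt A$; let $\Omega$ be its middle third. For $z\in\Omega$, let $b(z)$ be the largest $b\le w/3$ such that $F$ has area $\le\eps_0$ on $D(z,b)$. The function $b$ is positive and $1$-Lipschitz.

For $t\le w/3$, a $2t$-separated subset of $\{b<t\}$ has at most $C\sqrt A$ points. So $\{b<t\}$ has Lebesgue measure $\le C\sqrt A\,t^2$, and the radii of the circles meeting it have measure $\le C\sqrt A\,t$. The first bound gives
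$$\int_\Omega\frac1b=\int_0^\infty|\{b<t\}|\,\frac{dt}{t^2}\le C .$$
Hence some circle $|z|=r$ in $\Omega$ satisfies both $\int d\theta/b\le C\sqrt A$ and $b\ge c/A$. Smooth the function $b(re^{i\theta})/r$ by a Whitney partition of unity. Then multiply it by a small constant, adjusted so that $\ell$ is an integer.
\end{proof}

The discs in (2) below will be called \emph{anchors}.

\begin{proposition}\label{anchors}
Suppose that $X\subseteq\PP^N$ contains an entire curve but no rational curve, and let $0<\eps<\frac1{20}$. After permuting coordinates, there are an integer $m\ge1$ and a holomorphic map $h=(1,h_1,\dots,h_N)$ near $\{|\xi|\le2\}$, with $[h]$ taking values in $X$ and $h_1$ not rational, having the following property.

For a sequence of numbers $A\to\infty$, there are holomorphic maps $F:\C\to X$ with a collar of size $A$ such that:
\begin{itemize}
\item[(1)] $F$ has area $\ge A^{1-5\eps}$ on $D(0,\frac12)$.
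\item[(2)] There are at least $A^{1/2+\eps/3}$ disjoint discs $D(z_k,r_k)\subset D(0,\frac34)$ such that $F(z_k+r_k\xi)\to[h(\xi)]$, uniformly in $k$ and $|\xi|\le2$.
\item[(3)] Put $\xi_k=(z-z_k)/r_k$. There are $\nu_k\in\C\cup\{\infty\}$ with $|\nu_k|\ge1$ such that the functions
$$W_k=|1-\xi_k/\nu_k|^m(1+|\xi_k|)^{-2m}$$
satisfy $\sum W_k\le2$ on $\C$, $\sum W_k=o(1)$ outside $D(0,\frac34)$, and $\sum_{l\ne k}W_l=o(1)$ on $\{|\xi_k|\le\frac12\}$, uniformly in $k$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: many discs with a common limit.}
By \ref{conv}, $X$ contains an entire curve $f$ with bounded derivative and infinite area. Its area on $D(0,r)$ is $O(r^2)$. So there are rescalings $G(z)=f(rz)$ with area $T\to\infty$ on $D(0,1)$ and area $\le100T$ on $D(0,8)$. By Lemma \ref{collar}, there is a disc $D$ between $D(0,1)$ and $D(0,2)$ such that $G|_{\partial D}$ has length $O(\sqrt T)$.

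Let $l_0,l_1$ be a random orthonormal pair of linear forms, and put $q=(l_0:l_1)\circ G$ on $D$. By Crofton's formula, the mean of $S_q$ is the area of $G$ on $D$. The mean of $L_q$ is $O(\sqrt T)$, since $(|l_0|^2+|l_1|^2)^{-1/2}$ has finite mean at each point.

Call a simple island \emph{bad} if $|l_0|^2+|l_1|^2<t^2$ at the image of its centre, the centre being the point over the centre of the corresponding disc in $\PP^1$. The centres are among the intersections of $G(D)$ with five random hyperplanes. Given such a hyperplane, each intersection point satisfies this inequality with probability $O(t^2)$. So the mean number of bad islands is $O(t^2T)$. Fix $t$ small. By \ref{conv}~(iii), some pair $l_0,l_1$ has at least $T/2$ simple islands which are not bad. On at least $T/4$ of them, $G$ has area $\le400$.

Parametrize these islands through $q$. By \ref{conv}~(ii), the resulting maps to $X$ form a normal family. No limit is constant, because the islands are not bad. By Koebe's theorems, the islands contain discs $D(z_k,3r_k)$ such that the maps $G(z_k+r_k\xi)$, $|\xi|<3$, again form a normal family without constant limits.

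Cover the closure of this family by at most $\log T$ sets whose diameters tend to zero, and keep the set containing most of the maps. Along a subsequence, we obtain at least $T/(4\log T)$ discs whose maps converge to one non-constant map $[h]$. After shrinking all $r_k$ by a fixed factor, we may assume that its image lies in $\{Z_0\ne0\}$. Some coordinate, say $h_1$, is not rational, since $X$ has no rational curve. Each disc has area $\ge c$, so there are $O(T)$ of them.

{\it Step 2: separation.}
Put $M=T^{\eps/20}$ and fix $m>20/\eps$. For given $k$, at most $CM^8$ indices $l$ satisfy
$$M^{-3}r_k<r_l\le r_k,\qquad |z_l-z_k|<Mr_k .$$
Choosing discs greedily by decreasing radius, we keep at least $cT/(M^8\log T)$ of them, with no such pair $k\ne l$. Draw an arrow $k\to l$ if $r_l\le M^{-3}r_k$ and $|z_l-z_k|<Mr_k$. Put $p=\lceil T^{1/2-\eps}\rceil$.

For any choice of $\nu_k$, we have $W_k\le1$, and $W_k\le(4/M)^m$ outside the \emph{zone}
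$$\{|\xi_k|<M/4,\ |\xi_k-\nu_k|>1/M\}.$$
The zone contains $\{|\xi_k|\le\frac12\}$, and $TM^{-m}\to0$. So (3) holds once the zones are disjoint and, after the final rescaling, lie in $D(0,\frac34)$.

Suppose first that there is no directed path with $p$ vertices. Label each disc by the length of the longest path starting there. At least $T^{1/2+\eps/2}$ discs have the same label, and any two of these satisfy $|z_k-z_l|\ge M\max(r_k,r_l)$. Keep these discs and put $\nu_k=\infty$. Their zones are disjoint, and lie in $D(0,3)$ because $Mr_k\le4$. Apply Lemma \ref{collar} to $G(4z)$ with $A=100T$. All assertions follow.

Suppose next that there is a path $1\to2\to\dots\to p$. Put $\nu_k=\xi_k(z_{k+1})$ for $k<p$, and $\nu_p=\infty$. Then
$$D(z_l,Mr_l)\subset D(z_k,3Mr_k)\quad(l\ge k),\qquad 3Mr_{k+1}\le r_k/M .$$
So the zones are disjoint. The annuli $\{6Mr_k\le|z-z_k|\le12Mr_k\}$, for $2\le k\le p/2$, are disjoint and lie in $D(0,8)$. Hence one of them has area at most $A:=CT^{1/2+\eps}$. For this $k$, apply Lemma \ref{collar} to $G(z_k+6Mr_kz)$, and keep the discs with index $\ge k$. They and their zones now lie in $D(0,\frac12)$. Their number is at least $p/2\ge cA^{1-4\eps}$, which gives (1) and (2).
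\end{proof}

We keep the notation of Proposition \ref{anchors} for the rest of this section. Write $s=(s_0,\dots,s_N)$ for the pull-back of the coordinates. The symbol $C_0$ denotes constants depending only on $h$ and $m$.

A \emph{datum} is a triple $d=(n,b^0,b^1)$, where $b^0,b^1\in\C$ and $n$ is a bounded holomorphic function on $\{|\xi|>\frac18\}$ vanishing at infinity. Put $\|d\|=\max(\sup|n|,|b^0|,|b^1|)$. A holomorphic section $\tau$ of $F^*\OO(1)$ on $\{\frac18<|\xi_k|<1\}$ \emph{has datum $d$} at the $k$-th anchor if
$$\tau/s_0=n(\xi_k)+b^0+b^1\xi_k+G(\xi_k),$$
where the \emph{remainder} $G$ is holomorphic on the unit disc and is $O(\xi_k^2)$.

\begin{lemma}\label{peak}
For large $A$ and each datum $d$, there is a holomorphic section $T_kd$ of $F^*\OO(1)$ on $\{|\xi_k|>\frac18\}$, linear in $d$, which has datum $d$ at the $k$-th anchor and satisfies $|T_kd|\le C_0\|d\|W_k$.
\end{lemma}

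\begin{proof}
Write $\xi=\xi_k$ and $\phi=s_1/s_0$, so that $\phi\to h_1$ on $|\xi|\le2$. Assume first that $\nu_k=\infty$. We try
$$T_kd=ns_0+\sum_a c_a\,\frac{s_1-\phi(a)s_0}{\xi-a},$$
where $a$ runs over a finite subset of $\{0<|a|<\frac12\}$. Each fraction is holomorphic on $\C$.

We ask that the coefficients of $s_0$ and $s_1$ be $O(\xi^{-2m-1})$ at infinity, and that the sum over $a$, divided by $s_0$, have $1$-jet $b^0+b^1\xi$ at $0$. This prescribes $\sum c_a\psi(a)$ for the functions $\psi(a)$ in the list
$$a^i,\quad a^i\phi(a)\quad(0\le i<2m),\qquad \frac{\phi(a)-\phi(0)}a,\qquad\frac{\phi(a)-\phi(0)-a\phi'(0)}{a^2}.$$
For $\phi=h_1$ these functions are linearly independent, since $h_1$ is not rational. Fix $4m+2$ points $a$ at which their matrix of values is invertible. For large $A$ the system has a unique solution, and $|c_a|\le C_0\|d\|$. The estimate follows.

In general, $\chi=(1-\xi/\nu_k)^m$ and $1/\chi$ are uniformly bounded on $|\xi|\le\frac34$. Apply the first case to the datum read from the Laurent series of $(n+b^0+b^1\xi)/\chi$, and multiply the result by $\chi$.
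\end{proof}

Next we close the unit disc smoothly. Near its boundary we use the coordinates
$$x=\int\frac{d\theta}\rho\in\R/\ell\Z,\qquad y\in[-5,0],\qquad z=(1+y\rho(\theta))e^{i\theta}.$$
The metric $\rho^{-2}|dz|^2=(dy+y\rho'dx)^2+(1+y\rho)^2dx^2$ is uniformly positive definite. Its coefficients and the map $F$ have bounded derivatives of each order in $(x,y)$. By convention, a set $\{y\le a\}$ includes the rest of the disc, and a set $\{y\ge a\}$ includes everything attached to the disc.

\begin{lemma}\label{cap}
Let $V$ be a neighbourhood of $X$. There are a closed connected oriented surface $\Sigma$ containing the closed unit disc, a smooth map $u:\Sigma\to V$, and a metric on $\{y\ge-5\}$, with the following properties. The constants depend on $V$ but not on $A$.
\begin{itemize}
\item[(1)] $u=F$ on $\{y\le-1\}$, and the metric is $\rho^{-2}|dz|^2$ for $-5\le y\le-1$.
\item[(2)] The curvature and $u$ have bounded derivatives of each order, and the injectivity radius is $\ge c$ on $\{y\ge-4\}$.
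\item[(3)] The area of $\{y\ge-5\}$ and the genus of $\Sigma$ are at most $C\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
On $-1\le y\le0$, interpolate the metric to $dx^2+dy^2$, and make the map independent of $y$ near $y=0$. Join the images of the integer points of $\R/\ell\Z$ to a base point of $X$ by uniformly smooth paths in a fixed compact subset of $V$. This writes the boundary loop, up to a homotopy with bounded derivatives, as a product of $\ell$ based loops from a bounded family. By the Arzel\`a--Ascoli theorem and geodesic interpolation, we may take these loops from a finite list $\beta_1,\dots,\beta_e$ independent of $A$, each constant near its ends. Attach a cylinder $\R/\ell\Z\times[0,1]$ carrying the homotopy.

Since the loop bounds in $V$, its vector of multiplicities lies in the kernel of $\Z^e\to H_1(V,\Z)$. So it is a sum of $O(\ell)$ elements of a fixed basis of this kernel and their negatives. For each basis element, fix a smooth oriented surface mapping to $V$ whose boundary is the corresponding union of loops $\beta_i^{\pm1}$. Add $O(\ell)$ copies of these surfaces, so that in the whole boundary each $\beta_i$ occurs equally often with both signs. Join opposite occurrences in pairs by rectangular bands, mapped through $\beta_i$.

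The resulting oriented surface is built from finitely many local models, and $u$ is constant near its boundary. Round the corners and make the metric a product near the boundary. Close each boundary circle by a flat cylinder of height one whose far end is glued to itself by a reflection, and smooth the two cone points in a fixed way. Extend $u$ by a constant, and keep the component containing the disc. This gives (1), (2) and the area bound. The genus bound follows from the Gauss--Bonnet formula.
\end{proof}

\begin{setup}\label{holes}
{\bf The holes.}
The metric and the coordinate $z$ make $\Sigma$ a Riemann surface. Give $L=u^*\OO(1)$ the holomorphic structure defined by the pulled-back Chern connection. The tuple $s=u^*(Z_0,\dots,Z_N)$ has norm one. The form $\db s$ is bounded and is supported in $\{y\ge-1\}$.

Put $B=\{y\ge-4\}$. By Lemma \ref{cap}~(2), each point of $B$ is the centre of a holomorphic chart $\zeta$ onto the unit disc, in which the metric is uniformly comparable to $|d\zeta|^2$. We take the charts so small that $y$ varies by at most $\frac12$ on them. On each chart $L$ has a holomorphic frame $e$, of norm one at the centre, with $c\le|e|\le C$ and $s/e$ uniformly Lipschitz. At a point $q$ with $y<-3$ we take $\zeta=(z-q)/(c\rho(q))$.

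Set
$$\delta=(\log A)^{-2}.$$
Choose a maximal $C\delta$-separated set $\{q_j\}$ in $B$, with charts $\zeta_j$ and frames $e_j$. Here $C$ is so large that the \emph{holes} $\Delta_j=\{|\zeta_j|\le\delta\}$ are disjoint. There are $O(\ell\delta^{-2})$ holes. Partition $B'=B\cup\bigcup\Delta_j$ into Borel sets $B_j\subset\{|\zeta_j|\le C\delta\}$. All norms $\|\cdot\|$ below are supremum norms.
\end{setup}

\begin{lemma}\label{dbar}
Let $A$ be large. For every bounded $L$-valued $(0,1)$-form $\alpha$ supported in $B'$, there is a section $R\alpha$, linear in $\alpha$, with $\db R\alpha=\alpha$ away from the $q_j$, such that:
\begin{itemize}
\item[(1)] $|R\alpha|\le C\delta^{1/2}\|\alpha\|$ outside the holes.
\item[(2)] On $\Delta_j$, we have $R\alpha=(a_j/\zeta_j+f_j)e_j$ with $f_j$ continuous, $\|f_j\|\le C\delta^{1/2}\|\alpha\|$ and $|a_j|\le C\delta^2\|\alpha\|$.
\end{itemize}
\end{lemma}

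\begin{proof}
For a bounded function $\varphi$ supported in $D(0,Ct)$, put
$$(J\varphi)(\zeta)=\frac1\pi\int\varphi(\xi)\Big(\frac1{\zeta-\xi}-\frac1\zeta\Big)\,d^2\xi .$$
Then $\partial J\varphi/\partial\bar\zeta=\varphi$ away from $0$. The residue at $0$ is $O(t^2\|\varphi\|)$ and the continuous part is $O(t\|\varphi\|)$. Moreover $|J\varphi|\le Ct^3\|\varphi\|/|\zeta|^2$ for $|\zeta|\ge t$. We may assume that $\|\alpha\|=1$.

Suppose that $q_j\in\{y\ge-3\}$, so that its chart lies in $B$. Write $\alpha1_{B_j}=\varphi_j\,e_j\,d\bar\zeta_j$ and put
$$\tau_j=\chi(\zeta_j)\,(J\varphi_j)\,e_j .$$
Here $\chi$ is a fixed cut-off function, supported in the unit disc and equal to one on $D(0,\frac12)$. Then $|\tau_j|\le C\delta^3/|\zeta_j|^2$ outside $\Delta_j$. A ball of radius $t\in[\delta,1]$ contains $O(t^2/\delta^2)$ of the points $q_j$. So at any point, the sum of these $|\tau_j|$ over the holes not containing it is $O(\delta\log(1/\delta))$. The total error caused by $\db\chi$ is $O(\delta)$.

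Suppose that $y(q_j)<-3$. Since $\sum|s_i|^2=1$, we can write $\alpha1_{B_j}=\sum_i\varphi_{ji}s_i\,d\bar z$ with $|\varphi_{ji}|\le C/\rho(q_j)$. Let $\kappa$ be a cut-off function of $y$, equal to one on $\{y\le-2\}$ and to zero on $\{y\ge-1\}$. Put
$$\tau_j=\kappa\sum_i(J\varphi_{ji})\,s_i ,$$
where $J$ is taken in the coordinate $z-q_j$. As $\rho\ge c/A$, for $z\notin\Delta_j$ we have
$$\sum_i|J\varphi_{ji}|\le\frac{C\delta^3\rho(q_j)^2}{|z-q_j|^2}\le C\delta\int_{\Delta_j}\frac{d^2z'}{(|z-z'|+\delta/A)^2}.$$
The holes are disjoint, so these bounds add up to $O(\delta\log(A/\delta))=O(\delta^{1/2})$. This also bounds the error caused by $\db\kappa$.

In both cases $\tau_j/e_j$ has residue $O(\delta^2)$ and continuous part $O(\delta)$ on $\Delta_j$. Thus $R_0\alpha=\sum\tau_j$ satisfies (1) and (2). Also $\db R_0\alpha=\alpha+K\alpha$, where $K\alpha$ is supported in $B$ and $\|K\|\le C\delta^{1/2}$. Take $R=R_0(1+K)^{-1}$.
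\end{proof}

\begin{lemma}\label{solve}
Fix any subset of the anchors and let $A$ be large. Let $\alpha$ be as in Lemma $\ref{dbar}$, and let $d=(d_k)$ be data at these anchors. Put $\|d\|=\max\|d_k\|$ and $H=\|\alpha\|+\|d\|$. Then there is a section $\tau=\tau(\alpha,d)$ on $\Sigma\setminus\bigcup\{|\xi_k|\le\frac18\}$, linear in $(\alpha,d)$, with $\db\tau=\alpha$ away from the $q_j$ and with datum $d_k$ at the $k$-th anchor, such that:
\begin{itemize}
\item[(1)] $|\tau|\le C_0\|d\|+o(1)H$ outside the holes.
\item[(2)] On $\Delta_j$, we have $\tau=(a_j/\zeta_j+f_j)e_j$ with $f_j$ continuous, $\|f_j\|\le o(1)H$ and $|a_j|\le C\delta^2H$.
\end{itemize}
\end{lemma}

\begin{proof}
For data $d'$, put
$$\tau=\kappa\sum T_kd'_k+R\Big(\alpha-\db\kappa\cdot\sum T_kd'_k\Big).$$
Then $\db\tau=\alpha$. By Proposition \ref{anchors}~(3) and Lemmas \ref{peak} and \ref{dbar}, the estimates hold with $d'$ in place of $d$. On $|\xi_k|\le\frac12$, the section $\tau-T_kd'_k$ is holomorphic of norm $o(1)(\|\alpha\|+\|d'\|)$. So the data of $\tau$ differ from $d'$ by a linear term of this size. A Neumann series gives $d'$ for which they equal $d$.
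\end{proof}

Finally we prepare the curves to be grafted. From now on sections and data take values in $\C^{N+1}$, and the preceding lemmas are applied to each component.

\begin{setup}\label{grafts}
{\bf The grafts.}
Fix $0<\vartheta<\frac1{10}$ and a unit vector $v$ with $[v]\in X$. Any two points of $X$ lie on an irreducible curve. Take one through $[v]$ and $[h(0)]$, and pass to a double cover of its normalization which is ramified at a point over $[v]$. We get a curve $\gamma:\Gamma\to X$ through $[h(0)]$ and a point $p\in\Gamma$ with $\gamma(p)=[v]$ and $d\gamma(p)=0$.

Put $\LL=\gamma^*\OO(1)$, $\sigma=\gamma^*(Z_0,\dots,Z_N)$ and $e'=\sum\bar v_i\sigma_i$. Choose a coordinate disc $\{|w|\le1\}$ at $p$ on which $|\sigma/e'-v|\le\vartheta$. Note that $\sigma/e'=v+O(w^2)$.

Let $r=h^1(\Gamma,\LL(-2p))+1$. Choose general points $p_1,\dots,p_r$ near a point over $[h(0)]$, with coordinate discs $\{|w_i|\le1\}$ on which $|\sigma/\sigma_0-h(0)|\le\vartheta$. We take all $r+1$ discs disjoint. Let $\theta_i\in H^1(\Gamma,\LL(-2p))$ be the class of the principal part $\sigma_0/w_i$. By Serre duality it is a non-zero multiple of evaluation at $p_i$. So any $r-1$ of the $\theta_i$ form a basis, and there is a relation
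$$\sum\mu_i\theta_i=0,\qquad 0<|\mu_i|\le1 .$$
For $0<\lambda<\frac1{10}$, put $\lambda_i=\lambda\mu_i$.
\end{setup}

\begin{lemma}\label{graft}
Let $b\in\C^{N+1}$. Let $P$ be bounded and holomorphic on $\{|w|>\frac12\}\cup\{\infty\}$, and let $G_1,\dots,G_r$ be bounded and holomorphic on $\{|\xi|<\frac12\}$ with $G_i=O(\xi^2)$. Then there are vectors $c_i$ and a holomorphic section $t_\Gamma$ of $\LL^{\oplus(N+1)}$, defined outside the $r+1$ discs of radius $\frac12$, such that
\begin{align*}
t_\Gamma/e'&=P(w)+bw+Q(w),\\
t_\Gamma/\sigma_0&=g_i(w_i)+(h'(0)+c_i)\frac{\lambda_i}{w_i}+G_i\Big(\frac{\lambda_i}{w_i}\Big)
\end{align*}
on the respective annuli. Here $Q$ and $g_i$ are holomorphic on the unit disc, and $Q=O(w^2)$.

These objects depend affinely on $(P,b,G)$. Each of $c_i$, $Q-(\sigma/e'-v)$, $g_i-\sigma/\sigma_0$, and $t_\Gamma-\sigma$ outside the unit discs, has norm at most
$$C_\Gamma\big(\lambda+\lambda\|G\|+\lambda^{-1}(\|P-v\|+|b|)\big),$$
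where $C_\Gamma\ge1$ is independent of $\lambda$.
\end{lemma}

\begin{proof}
Finding $t_\Gamma-\sigma$ is a Cousin problem for $\LL(-2p)$. The terms containing $h'(0)$ do not contribute to its obstruction, since $\sum\lambda_i\theta_i=0$. So the obstruction is
$$\lambda\sum\mu_i\,\theta_i\otimes c_i+O\big(\lambda^2\|G\|+\|P-v\|+|b|\big),$$
where the second term is linear in $(P-v,b,G)$. The $\theta_i$ span, so a fixed right inverse gives vectors $c_i$ of the stated size for which it vanishes. Cut off the prescribed parts in fixed annuli, and apply a fixed bounded right inverse of $\db$ on the exact $\LL(-2p)$-valued forms. This gives $t_\Gamma$ and the remaining bounds.
\end{proof}

\section{Proof of Theorems}

In this section, we first prove Theorem \ref{ThB}, and then deduce Theorem \ref{ThA} and Corollary \ref{CorA}.

\begin{setup}
{\bf Proof of Theorem \ref{ThB}}
\end{setup}

If $X$ contains a rational curve, its multiple covers by $\PP^1$ prove the theorem. So we may apply Proposition \ref{anchors}, with $\eps$ so small that $(1-5\eps)(\frac12+\eta)>\frac12$.

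\medskip
{\it Step 1: the choices.}
Fix $C_0\ge1$, depending only on $h$ and $m$, large enough for \eqref{G} below. Let $\vartheta>0$ be small. It will be chosen in Step 4 in terms of $h$, $m$ and $U$ only.

For each unit vector $v$ over $X$, take a graft as in \ref{grafts}. Choose first $\lambda$ and then $\vartheta_v>0$ so that
\begin{equation}\label{choice}
C_\Gamma(\lambda+2C_0\lambda+\vartheta_v/\lambda)\le\vartheta/10 .
\end{equation}
Finitely many of the open sets $\{[v']:|v'|=1,\ |v'-v|<\vartheta_v\}$ cover $X$. Let $V$ be their union. From now on only these finitely many grafts occur, and $A\to\infty$.

Construct $\Sigma$, $u:\Sigma\to V$ and the holes by Lemma \ref{cap} and \ref{holes}. To each hole $\Delta_j$ assign a copy $\Gamma_j$ of a graft whose open set contains $u(q_j)$, and let $v_j$ be the vector of this graft. Multiplying $e_j$ by a constant of modulus one, we may assume that
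$$|(s/e_j)(q_j)-v_j|<\vartheta_{v_j}.$$
To each point $p_i$ of each $\Gamma_j$ assign its own anchor. This is possible because $\ell\delta^{-2}=O(\sqrt A\,(\log A)^4)$, while there are at least $A^{1/2+\eps/3}$ anchors. We discard the other anchors. We write $w_k,\lambda_k,c_k,g_k$ for the objects belonging to the point assigned to the $k$-th anchor.

\medskip
{\it Step 2: a fixed point problem.}
Put $\lambda_0=\delta^{7/4}$. The unknown is a pair $(\beta,d)$, with the maximum norm. Here $d$ is a family of data at the anchors, and $\beta$ is a bounded $L^{\oplus(N+1)}$-valued $(0,1)$-form supported in the annuli $\{\delta/2\le|\zeta_j|\le\delta\}$. Put
$$t_0=s+\tau(\beta-\db s,\,d),\qquad H=1+\|\beta\|+\|d\| .$$
Then $\db t_0=\beta$ away from the $q_j$. So on $|\zeta_j|<\delta/2$ we have $t_0/e_j=P_j(\zeta_j)+a_j/\zeta_j$ with $P_j$ holomorphic. By Lemma \ref{solve}~(2),
\begin{equation}\label{P}
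\|P_j-v_j\|\le\vartheta_{v_j}+o(1)H,\qquad |a_j|/\lambda_0\le C\delta^{1/4}H .
\end{equation}
Let $G_k$ be the remainder of $t_0$ at the $k$-th anchor, restricted to $|\xi_k|<\frac12$. Lemma \ref{solve}~(1) and Cauchy's formula on $|\xi_k|=\frac34$ give
\begin{equation}\label{G}
\|G_k\|\le C_0(1+\|d\|)+o(1)H .
\end{equation}

Apply Lemma \ref{graft} on $\Gamma_j$, with $P(w)=P_j(\lambda_0/w)$, with $b=a_j/\lambda_0$, and with the $G_k$ of its anchors. We obtain $t_{\Gamma_j}$, $Q_j$, $c_k$ and $g_k$. Put $\chi_j=\chi(\zeta_j/\delta)$, and let $d_k(s)$ be the datum of $s$ at the $k$-th anchor. Define
\begin{align*}
\beta'&=-\sum_j\db\chi_j\cdot Q_j(\lambda_0/\zeta_j)\,e_j,\\
d'_k&=\big(g_k(\lambda_k/\xi)-g_k(0),\ g_k(0),\ h'(0)+c_k\big)-d_k(s).
\end{align*}
The map $\Phi:(\beta,d)\mapsto(\beta',d')$ is affine.

We have $Q_j=O(w^2)$, and $|\lambda_0/\zeta_j|\le2\delta^{3/4}$ on the support of $\db\chi_j$. So the Schwarz lemma gives
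$$\|\beta'\|\le C\delta^{-1}\delta^{3/2}\max\|Q_j\|\le o(1)H .$$
By \eqref{choice}, \eqref{P} and \eqref{G}, the bound in Lemma \ref{graft} is at most
\begin{equation}\label{E}
\frac{\vartheta}{10}(1+\|d\|)+o(1)H .
\end{equation}
Also $d_k(s)=(0,h(0),h'(0))+o(1)$, and $|\sigma/\sigma_0-h(0)|\le\vartheta$ on the discs $|w_k|\le1$. Hence
$$\|d'\|\le2\vartheta+\frac\vartheta5(1+\|d\|)+o(1)H .$$
These bounds hold for all $(\beta,d)$. Thus, for large $A$, the linear part of $\Phi$ has norm $\le\frac12$, and $\|\Phi(0)\|\le3\vartheta$. So $\Phi$ has a fixed point $(\beta,d)$, of norm $\le6\vartheta$. We use it from now on.

\medskip
{\it Step 3: the curve.}
Remove from $\Sigma$ the discs $\{|\zeta_j|\le\lambda_0\}$ and $\{|\xi_k|\le|\lambda_k|\}$. Remove from each $\Gamma_j$ the discs $\{|w|\le2\lambda_0/\delta\}$ and $\{|w_k|\le2|\lambda_k|\}$. Glue along the \emph{necks}
$$\lambda_0<|\zeta_j|<\delta/2\ \ \text{by}\ \ \zeta_jw=\lambda_0,\qquad |\lambda_k|<|\xi_k|<\tfrac12\ \ \text{by}\ \ \xi_kw_k=\lambda_k .$$
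The result is a compact connected Riemann surface $S$. Identifying the frames $e_j=e'$ and $s_0=\sigma_0$ on the necks gives a holomorphic line bundle $L_S$ on $S$.

The Laurent expansions above extend $t_0$ and the $t_{\Gamma_j}$ over the necks. On the part of $S$ coming from $\Sigma$, put
$$t=t_0+\sum_j\chi_j\,Q_j(\lambda_0/\zeta_j)\,e_j .$$
Then $\db t=\beta-\beta'=0$. On a neck of the first kind,
$$t/e_j=P_j(\zeta_j)+a_j/\zeta_j+Q_j(\lambda_0/\zeta_j)=t_{\Gamma_j}/e' .$$
On a neck of the second kind, the equality $d=d'$ gives
$$t/s_0=g_k(\lambda_k/\xi_k)+(h'(0)+c_k)\xi_k+G_k(\xi_k)=t_{\Gamma_j}/\sigma_0 .$$
Therefore $t$ and the $t_{\Gamma_j}$ define $N+1$ holomorphic sections of $L_S$, again denoted by $t$.

\medskip
{\it Step 4: the image.}
In this step the constants in $O(\vartheta)$ depend only on $h$ and $m$, provided that $A$ is large. We use Lemma \ref{solve}, \eqref{P} and \eqref{E}.
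\begin{itemize}
\item On $\Sigma$, outside the holes and the discs $|\xi_k|<\frac12$, we have $|t-s|=O(\vartheta)$.
\item For $\lambda_0<|\zeta_j|\le\delta$, we have $|t/e_j-v_j|=O(\vartheta)$. Indeed, $|a_j/\zeta_j|\le C\delta^{1/4}$ and $\|Q_j\|\le2\vartheta$.
\item For $|\lambda_k|<|\xi_k|\le\frac12$, we have $|t/s_0-s/s_0|=O(\vartheta)$. Indeed, the regular part of this difference is $O(\vartheta)$ by Cauchy's formula, and its principal part is bounded by the oscillation of $g_k$.
\item On $\Gamma_j$, outside the unit coordinate discs, we have $|t-\sigma|=O(\vartheta)$.
\end{itemize}
These regions cover $S$. Each of $s$, $v_j$, $s/s_0$ and $\sigma$ has norm $\ge1$, and represents a point within $O(\vartheta)$ of $X$. So for $\vartheta$ small, $t$ vanishes nowhere and defines a holomorphic map $\gamma:S\to U$ with $\gamma^*\OO(1)=L_S$.

\medskip
{\it Step 5: genus and degree.}
The frames used for gluing extend over the removed discs, so $\deg L_S$ is the sum of $\deg L$ and the degrees of the grafts. By Proposition \ref{anchors}~(1) and Lemma \ref{cap},
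$$\deg\gamma\ \ge\ \int_\Sigma u^*\omega\ \ge\ A^{1-5\eps}-C\sqrt A\ \ge\ \tfrac12A^{1-5\eps}.$$
Each graft, together with its necks, adds a bounded amount to the genus. Hence
$$g(S)\le g(\Sigma)+C\ell\delta^{-2}\le C\sqrt A\,(\log A)^4 .$$
By the choice of $\eps$, this is at most $(\deg\gamma)^{1/2+\eta}$ for large $A$. Theorem \ref{ThB} is proved.

\begin{setup}
{\bf Proof of Theorem \ref{ThA}}
\end{setup}

The implication $(2)\Rightarrow(3)$ is clear, and $(3)\Rightarrow(1)$ follows from Theorem \ref{ThB}.

For $(1)\Rightarrow(2)$ we use the usual arguments of \cite{Br} and \cite{De}. There are a neighbourhood $U$ of $X$ and a constant $C$ such that $|\varphi'(0)|\le C$ for all holomorphic maps $\varphi:D(0,1)\to U$. Otherwise \ref{conv}~(ii), applied in shrinking neighbourhoods, would give an entire curve in $X$. In particular $U$ contains no entire curve, so every curve $\gamma:S\to U$ has genus $\ge2$. Applying the bound on the universal cover of $S$, we see that $\gamma^*\omega$ is at most a fixed multiple of the Poincar\'e area form. The Gauss--Bonnet formula then gives $\deg\gamma\le C'(2g(S)-2)$. Theorem \ref{ThA} is proved.

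\begin{setup}
{\bf Proof of Corollary \ref{CorA}}
\end{setup}

By Theorem \ref{ThA}, $X$ and all its subvarieties are Brody hyperbolic. By \cite{QT1}, every reduced irreducible compact hyperbolic complex space is of general type. This gives the first assertion.

If $X$ is klt, we conclude as in \cite{HMZ}. The divisor $K_X$ is big. It is nef by the cone theorem \cite[Theorem 3.7]{KM}, since $X$ has no rational curve. By \cite[Theorem 3.3]{KM}, a multiple of $K_X$ defines a crepant birational morphism onto a klt variety with ample canonical divisor. Its fibres are rationally chain connected by \cite[Corollary 1.5]{HM}, hence are points. So the morphism is an isomorphism, and $K_X$ is ample.

\end{document}
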